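\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dd}{\mathrm d}
\newcommand{\AF}{\mathrm{AF}}
\newcommand{\eps}{\varepsilon}
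\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Av}{Av}

\title[N\'eel order with weak anisotropy]{N\'eel order at positive temperature in the two-dimensional quantum antiferromagnet with weak anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spin-$S$ quantum XXZ antiferromagnet on $\Z^2$ with easy-axis anisotropy $\Delta$. For every $S\ge1$ and every $\Delta>1$, we prove N\'eel order at all inverse temperatures $\beta\ge C(S)\log\frac{2\Delta}{\Delta-1}$, with an order parameter bounded below uniformly in $\Delta$. The logarithm is optimal. Fr\"ohlich and Lieb (1978) proved order for $\Delta$ above an $S$-dependent threshold and left weak anisotropy open. For $S=1/2$, our result covers $\Delta\ge9/5$ and the XY model with any nonzero anisotropy; the remaining cases are reduced to a statement about ground states.
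\end{abstract}

\maketitle

\section{Introduction and main results}

Fix a spin $S\in\{\frac12,1,\frac32,\dots\}$ and couplings $J_1,J_2\in[0,1]$. For even $L\ge4$, let $\T_L:=(\Z/L\Z)^2$ and $N:=L^2$. The quantum antiferromagnet on $\T_L$ has the Hamiltonian
\begin{equation}\label{eq:H-AF}
 H^{\AF}:=\sum_{xy}\bigl(J_1S^1_xS^1_y+J_2S^2_xS^2_y+S^3_xS^3_y\bigr)
 \qquad\text{on }\bigotimes_{x\in\T_L}\mathbb C^{2S+1},
\end{equation}
where $S^1_x,S^2_x,S^3_x$ are the spin-$S$ matrices at $x$ and the sum runs over the $2N$ nearest-neighbor edges. The choice $J_1=J_2=1/\Delta$ is the XXZ model with anisotropy $\Delta$, and $J_2=0$ is the anisotropic XY model. We write $\langle\cdot\rangle^{\AF}_{L,\beta}$ for the Gibbs state at inverse temperature $\beta$.

The strength of the anisotropy and the N\'eel order parameter are
\begin{equation}\label{eq:order-parameter}
 \eps:=1-\max\{J_1,J_2\},\qquad
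 M^{\AF}_\Lambda:=\frac1{\abs\Lambda}\sum_{x\in\Lambda}(-1)^{x_1+x_2}S^3_x .
\end{equation}

\begin{theorem}\label{thm:main}
Let $S\ge1$, or let $S=1/2$ and $J_1+J_2\le10/9$. There exist $c=c(S)>0$ and $C=C(S)<\infty$ such that, whenever $\eps>0$,
\begin{equation}\label{eq:LRO}
 \liminf_{L=2^j\to\infty}\bigl\langle (M^{\AF}_{\T_L})^2\bigr\rangle^{\AF}_{L,\beta}\ge c,
 \qquad\forall\beta\ge C\log(2/\eps).
\end{equation}
\end{theorem}

Thus for $S\ge1$ an arbitrarily weak easy-axis anisotropy produces a phase transition at positive temperature, which is impossible at $\eps=0$ by the Mermin--Wagner theorem \cite{MW66}. In Section~\ref{sec:optimal} we deduce that there are two Gibbs states with opposite staggered magnetizations. We also show there that the left side of \eqref{eq:LRO} is at most $C\beta/\log(2/\eps)$, so the logarithm cannot be replaced by a smaller order. A critical temperature of order $1/\log(1/\eps)$ is also what simulations indicate \cite{CRTVV03}.

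For the spin-$1/2$ XXZ model, Theorem~\ref{thm:main} requires $\Delta\ge9/5$, and we do not settle the range $1<\Delta<9/5$. Our second result reduces that range to zero temperature. By a \emph{periodic ground state} we mean a state $\nu$ of the system on $\Z^2$ that minimizes the energy per site among the states invariant under $\{x:x_1+x_2\text{ even}\}$. It is \emph{N\'eel ordered} if $\nu((M^{\AF}_\Lambda)^2)$ has a positive limit along squares $\Lambda\uparrow\Z^2$.

\begin{theorem}\label{thm:transfer}
Let $S\ge1/2$ and $J_1,J_2\in[0,1]$. If every periodic ground state is N\'eel ordered, then there exist $c>0$ and $\beta_0<\infty$ such that the inequality in \eqref{eq:LRO} holds for all $\beta\ge\beta_0$.
\end{theorem}

Ginibre \cite{Gin69} and Robinson \cite{Rob69} established phase transitions for quantum spins close to the Ising limit. Fr\"ohlich and Lieb \cite{FL78} combined chessboard estimates with a Peierls argument and proved order in the two-dimensional XXZ antiferromagnet for $\Delta$ above a threshold that tends to $1$ as $S\to\infty$. They left open whether every $\Delta>1$ suffices at a fixed $S$. Theorem~\ref{thm:main} answers this for all $S\ge1$. Arbitrary anisotropy had been treated for classical spins by Malyshev \cite{Mal75} and for the spin-$1/2$ ferromagnet by Kennedy \cite{Ken85}. In both of those models the ground states are explicit, whereas those of \eqref{eq:H-AF} are not.

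The situation is different in three or more dimensions, where infrared bounds give order at low temperature without any anisotropy \cite{DLS78,KLS88a}. In two dimensions the thermal part of the infrared bound is not integrable, and that method gives order only in the ground state. This was done for the Heisenberg model with $S\ge1$ in \cite{NP86,AKLT88}, for the XY model in \cite{KLS88b}, and for the XXZ model in \cite{KK88}; see \cite{BU22} for a survey. Ground-state N\'eel order in the square-lattice Heisenberg model has recently been addressed by a bootstrap method \cite{CWNSK26}, which we do not use. Our restriction for $S=1/2$ comes from the sum rule of Kennedy, Lieb and Shastry \cite{KLS88a}, applied as by Kubo and Kishi \cite{KK88}.

Our strategy is taken from Jiang and Lang \cite{JL26}, who proved that the classical Ising antiferromagnet stays ordered in a weak field at every subcritical temperature. They estimate only the probability that \emph{all} blocks of the torus are bad, through a volume-order comparison with a reference point where order is known. The chessboard estimate then turns this into a cost for each bad block. We take zero temperature as the reference point. No coarse graining is available there, and the main step is to supply one: every state whose free energy is close to the minimum has magnetized blocks. Such a state need not be reflection positive, so the usual infrared bound does not apply to it. We prove a substitute by measuring the spins weakly and applying Gaussian domination to each outcome. The use of free energy to exclude a range of block values has a precedent in \cite{BK06}.

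Section~\ref{sec:prelim} fixes the notation and states the known inputs. Section~\ref{sec:coarse} proves the infrared bound for arbitrary states and the coarse-graining estimate. In Section~\ref{sec:chessboard} we convert that estimate into bounds on the probability of bad blocks. Section~\ref{sec:order} completes the proofs of both theorems and discusses optimality.

\section{Preliminaries}\label{sec:prelim}

A state on $\T_L$ is a density matrix $\rho$, and $\rho(A):=\Tr(\rho A)$. The letter $C$ denotes finite constants that may change from line to line. Unless stated otherwise, they depend only on $S$.

\subsection{The ferromagnetic formulation}

Rotate the spins at the sites with $x_1+x_2$ odd by the angle $\pi$ about the second axis. With $S^\pm=S^1\pm iS^2$, the Hamiltonian and the order parameter become
\begin{equation}\label{eq:H}
 H=-\sum_{xy}S^3_xS^3_y-K_+-K_-,\qquad M=\frac1N\sum_xS^3_x,
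\end{equation}
where
\[
 K_+:=\frac{J_1+J_2}4\sum_{xy}(S^+_xS^+_y+S^-_xS^-_y),\qquad
 K_-:=\frac{J_1-J_2}4\sum_{xy}(S^+_xS^-_y+S^-_xS^+_y).
\]
We work with $H$ from now on. Let $Z:=\Tr e^{-\beta H}$ and $\omega:=e^{-\beta H}/Z$.

We use the basis $|\sigma\rangle$, $\sigma\in\{-S,\dots,S\}^{\T_L}$, in which $S^3_x|\sigma\rangle=\sigma_x|\sigma\rangle$, and we identify functions of $\sigma$ with diagonal operators. The diagonal of a state is a probability law for $\sigma$. The diagonal of $\omega$ is denoted by $\Pp$. Each nonzero matrix element of $K_+$ changes $\sigma$ by $\pm(\ind_x+\ind_y)$ for some edge $xy$, and each one of $K_-$ changes it by $\pm(\ind_x-\ind_y)$.

For a state $\rho$, define the mean bond correlations
\[
 q_1:=\frac1{2N}\sum_{xy}\rho(S^1_xS^1_y),\quad
 q_2:=-\frac1{2N}\sum_{xy}\rho(S^2_xS^2_y),\quad
 q_3:=\frac1{2N}\sum_{xy}\rho(S^3_xS^3_y).
\]
Then $\abs{q_i}\le S^2$ and
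\begin{equation}\label{eq:energies}
 \rho(H)=-2N(J_1q_1+J_2q_2+q_3),\qquad \rho(K_\pm)=N(J_1\pm J_2)(q_1\pm q_2).
\end{equation}

\subsection{The excess free energy}

Let $\Ent(\rho):=-\Tr\rho\log\rho$ and $D(A\|B):=\Tr A(\log A-\log B)$. The \emph{excess free energy} of $\rho$ is
\begin{equation}\label{eq:excess}
 \cE(\rho):=\beta^{-1}D(\rho\|\omega)=\rho(H)-\beta^{-1}\Ent(\rho)+\beta^{-1}\log Z\ge0 .
\end{equation}
For self-adjoint $F$, the Gibbs variational principle reads
\begin{equation}\label{eq:variational}
 \sup_\rho\{\rho(F)-\beta\cE(\rho)\}=\log\bigl(Z^{-1}\Tr e^{F-\beta H}\bigr).
\end{equation}
If $E_0$ is the lowest eigenvalue of $H$, then $Z\ge e^{-\beta E_0}$, and hence
\begin{equation}\label{eq:energy-upper}
 \rho(H)\le E_0+\cE(\rho)+\beta^{-1}N\log(2S+1).
\end{equation}

The next lemma is the only place where the proof of Theorem~\ref{thm:main} uses the anisotropy.

\begin{lemma}\label{lem:energies}
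Suppose $\eps>0$. Every state $\rho$ satisfies
\[
 \max\{q_1,q_2\}\le q_3+\frac{\cE(\rho)}{2N\eps},\qquad
 J_1q_1+J_2q_2+q_3\ge S^2-\frac{\cE(\rho)}{2N}-\frac{\log(2S+1)}{2\beta}.
\]
\end{lemma}

\begin{proof}
In the original variables, $q_i$ is the mean of $-S^i_xS^i_y$ for each $i$. A global rotation by $\pi/2$ about the second axis therefore exchanges $q_1$ and $q_3$, and it preserves $q_2$ and the entropy. The rotated state has excess free energy $\cE(\rho)-2N(1-J_1)(q_1-q_3)$, which must be nonnegative. This gives the bound on $q_1$, and a rotation about the first axis gives the bound on $q_2$. The second inequality follows from \eqref{eq:energy-upper}, since the configuration $\sigma\equiv S$ shows that $E_0\le-2NS^2$.
\end{proof}

There are two natural ways to reweight a state by a function of $\sigma$. The following comparison between them is a standard bound on the information gained in a measurement, a notion due to Groenewold \cite{Gro71}.

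\begin{lemma}\label{lem:reweight}
Let $\rho$ be a state and let $w>0$ be a function of $\sigma$ with $\rho(w)=1$. The states
\[
 \rho_w:=w^{1/2}\rho\,w^{1/2},\qquad \rho^w:=\rho^{1/2}w\rho^{1/2}
\]
have the same entropy, and $D(\rho^w\|\rho)\le\rho(w\log w)$.
\end{lemma}

\begin{proof}
With $X=w^{1/2}\rho^{1/2}$, the two states are $XX^*$ and $X^*X$, so they have the same spectrum. Let $Y_\sigma:=\rho^{1/2}|\sigma\rangle\langle\sigma|\rho^{1/2}$. Then $\rho=\sum_\sigma Y_\sigma$ and $\rho^w=\sum_\sigma w(\sigma)Y_\sigma$. The function $D$ is jointly convex \cite{Lin74} and homogeneous of degree one, hence subadditive. Therefore
\[
 D(\rho^w\|\rho)\le\sum_\sigma D\bigl(w(\sigma)Y_\sigma\|Y_\sigma\bigr)
 =\sum_\sigma w(\sigma)\log w(\sigma)\Tr Y_\sigma=\rho(w\log w).\qedhere
\]
\end{proof}

\subsection{The reflection positivity input}

Let $(f,g):=\sum_xf_xg_x$ for $f,g\in\R^{\T_L}$, and let $\cL$ be the graph Laplacian, so that $(f,\cL g)=\sum_{xy}(f_x-f_y)(g_x-g_y)$. When $2\ell$ divides $L$, we tile $\T_L$ by $n:=N/\ell^2$ disjoint $\ell\times\ell$ squares, called \emph{blocks}. For a block $B$ we set
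\[
 M_B:=\ell^{-2}\sum_{x\in B}\sigma_x .
\]

The interaction across an edge $xy$ is $-\sum_\alpha C_x^\alpha C_y^\alpha$, where the matrices $C^\alpha\in\{\sqrt{J_1}S^1,\,i\sqrt{J_2}S^2,\,S^3\}$ are all real. Hence $\omega$ is reflection positive with respect to lines bisecting edges. We need two classical consequences.

\begin{proposition}\label{prop:RP}
Let $\beta>0$.
\begin{enumerate}
\item[(i)] \textup{(Gaussian domination \cite{DLS78,FILS78}; see also \cite{BU22}.)} For every $g\in\R^{\T_L}$,
\[
 \Tr e^{-\beta H+\beta(g,\cL\sigma)}\le e^{\frac\beta2(g,\cL g)}Z .
\]
\item[(ii)] \textup{(Chessboard estimate \cite{FL78,FILS78}; see also \cite{Bis09}.)} If $2\ell$ divides $L$, then for every $m>0$ and every set $\cA$ of blocks,
\[
 \Pp\bigl[\abs{M_B}<m\text{ for all }B\in\cA\bigr]\le\Pp\bigl[\abs{M_B}<m\text{ for all blocks }B\bigr]^{\abs\cA/n}.
\]
\end{enumerate}
\end{proposition}

By \eqref{eq:variational}, part (i) is equivalent to
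\begin{equation}\label{eq:GD}
 \cE(\rho)\ge\rho\bigl((g,\cL\sigma)\bigr)-\tfrac12(g,\cL g),
 \qquad\forall\text{ states }\rho,\ \forall g\in\R^{\T_L}.
\end{equation}

\section{Coarse graining at small excess free energy}\label{sec:coarse}

In this section we prove that every state with small excess free energy has magnetized blocks. The excess is allowed to be proportional to the volume. This is essential for Section~\ref{sec:chessboard}, but it prevents us from treating the Fourier modes one at a time.

For $k\in(2\pi/L)\T_L$, let
\[
 a(k):=\frac{\cos k_1+\cos k_2}2,\qquad
 G(k):=\frac1N\,\rho\Bigl(\Bigl|\sum_xe^{ik\cdot x}\sigma_x\Bigr|^2\Bigr),
\]
and write $\Av[f]:=N^{-1}\sum_kf(k)$. The symbol of $\cL$ is $4(1-a)$. We have $G\ge0$ and
\begin{equation}\label{eq:sum-rule}
 \Av[G]\le S^2,\qquad \Av[aG]=q_3 .
\end{equation}
We also set
\begin{equation}\label{eq:u}
 u:=\max\{0,\ J_1q_1+J_2q_2,\ J_1q_2+J_2q_1\}\le2S^2 .
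\end{equation}

\subsection{An infrared bound for arbitrary states}

\begin{proposition}\label{prop:infrared}
Let $W\ge0$ and $\gamma$ be real functions of $a(k)$, with $W=0$ where $a<0$. For every $\eta>0$ and every state $\rho$,
\begin{equation}\label{eq:infrared}
\begin{aligned}
 \Av\bigl[4(1-a)W\gamma G\bigr]\le{}&
 \Av\bigl[2(1-a)W\gamma^2\bigr]+\frac u2\Av\bigl[(1+a)W\bigr]\\
 &+\Av\Bigl[\Bigl(\frac W{2\beta}+2\eta(1-a)W^2\gamma^2\Bigr)G\Bigr]
 +C\eta\Av[W]^2+\frac{\cE(\rho)}{\eta N}.
\end{aligned}
\end{equation}
\end{proposition}

If one drops the second line and optimizes over $\gamma$, this becomes the ground-state bound $G^2\le\frac u4\frac{1+a}{1-a}$ of \cite{KLS88a}.

\begin{proof}
Let $A$ and $\Gamma$ be the convolution operators on $\R^{\T_L}$ with symbols $\sqrt W$ and $\gamma$. Sample $\sigma$ from the diagonal of $\rho$, let $\xi$ be an independent standard Gaussian vector in $\R^{\T_L}$, and set
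\[
 z:=\sqrt\eta\,A\sigma+\xi .
\]
Let $\varphi$ and $p$ be the densities of $\xi$ and $z$, and let $w_z(\sigma):=\varphi(z-\sqrt\eta A\sigma)/p(z)$. Then $\rho(w_z)=1$, and the diagonal of $\rho_{w_z}$ is the conditional law of $\sigma$ given $z$. We estimate $\E\,\cE(\rho_{w_z})$ from both sides.

For the lower bound, apply \eqref{eq:GD} to $\rho_{w_z}$ with $g:=\sqrt\eta\,A\Gamma z$ and average over $z$. Since $\xi$ is centered and independent of $\sigma$,
\begin{equation}\label{eq:gain}
\begin{aligned}
 \E\,\cE(\rho_{w_z})&\ge\E(g,\cL\sigma)-\tfrac12\E(g,\cL g)\\
 &=\eta N\Av\bigl[(1-a)\bigl(4W\gamma G-2W\gamma^2-2\eta W^2\gamma^2G\bigr)\bigr].
\end{aligned}
\end{equation}

For the upper bound, we first compute the change in energy. Since
\[
 \int\varphi(z-v)^{1/2}\varphi(z-v')^{1/2}\,\dd z=e^{-\norm{v-v'}^2/8},
\]
the state $\E\rho_{w_z}$ is obtained by multiplying the $(\sigma,\sigma')$ entry of $\rho$ by $e^{-\eta\norm{A(\sigma-\sigma')}^2/8}$. Put $W_0:=\Av[W]$ and $W_1:=\Av[aW]$, so that $0\le W_1\le W_0$. As $W$ is symmetric in $k_1,k_2$, we have $\norm{A(\ind_x\pm\ind_y)}^2=2(W_0\pm W_1)$ for every edge $xy$. Using \eqref{eq:H}, \eqref{eq:energies} and $\abs{1-e^{-t}-t}\le t^2/2$ for $t\ge0$, we obtain
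\begin{equation}\label{eq:energy-cost}
\begin{aligned}
 \E\rho_{w_z}(H)-\rho(H)&=\sum_\pm\bigl(1-e^{-\eta(W_0\pm W_1)/4}\bigr)\rho(K_\pm)\\
 &\le\frac{\eta N}2\bigl[W_0(J_1q_1+J_2q_2)+W_1(J_1q_2+J_2q_1)\bigr]+CN\eta^2W_0^2\\
 &\le\frac{\eta Nu}2(W_0+W_1)+CN\eta^2W_0^2 .
\end{aligned}
\end{equation}

Next we bound the loss of entropy. Since $\E w_z\equiv1$, we have $\E\rho^{w_z}=\rho$. Lemma~\ref{lem:reweight} therefore gives
\[
 \Ent(\rho)-\E\Ent(\rho_{w_z})=\E D(\rho^{w_z}\|\rho)\le\E\log\frac{\varphi(z-\sqrt\eta A\sigma)}{p(z)} .
\]
Replacing $p$ by $\varphi$ can only increase the right side, because $\int p\log(p/\varphi)\ge0$. Hence
\begin{equation}\label{eq:entropy-cost}
 \Ent(\rho)-\E\Ent(\rho_{w_z})\le\frac\eta2\,\E\norm{A\sigma}^2=\frac{\eta N}2\Av[WG].
\end{equation}

By \eqref{eq:excess}, the difference $\E\,\cE(\rho_{w_z})-\cE(\rho)$ is at most the right side of \eqref{eq:energy-cost} plus $\beta^{-1}$ times the right side of \eqref{eq:entropy-cost}. Comparing with \eqref{eq:gain} and dividing by $\eta N$ proves \eqref{eq:infrared}.
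\end{proof}

\subsection{The magnetization of blocks}

For $r\in(0,1]$, define
\[
 s:=\sqrt{\frac{1+a}{1-a}},\qquad
 I(r):=\int_{[-\pi,\pi]^2}a\,s\,\ind_{\{1-a<r^2\}}\frac{\dd k}{(2\pi)^2},\qquad I:=I(1).
\]
The singularity of $s$ at $k=0$ is integrable, so $I(r)\to0$ as $r\downarrow0$. The constant $I=0.646\ldots$ is the one in \cite{KLS88a}; we use only $I<0.65$. Let $t_0:=2$ if $S\ge1$ and $t_0:=10/9$ if $S=1/2$, and put
\begin{equation}\label{eq:margin}
 b:=\frac{t_0I}4,\qquad \mu:=\frac{S^2}{2(1+t_0)}-\frac{t_0I^2}8 .
\end{equation}
Then $\mu>0$. Indeed, $\mu\ge\frac16-\frac{I^2}4$ for $S\ge1$, while $8\mu=\frac9{19}-\frac{10}9I^2>0.473-0.470$ for $S=1/2$.

\begin{lemma}\label{lem:blocks}
Let $\theta\in(0,1/2]$, $r\in(0,1]$ and $\ell\ge1$, and suppose that
\begin{equation}\label{eq:beta-condition}
 \beta\ge\theta^{-2}\log(2\ell/\theta).
\end{equation}
For all sufficiently large multiples $L$ of $2\ell$, every state with $\cE(\rho)\le\theta^4n$ satisfies
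\begin{equation}\label{eq:blocks}
 \Av\bigl[aG\,\ind_{\{1-a<r^2\}}\bigr]\le\frac1n\sum_B\rho(M_B^2)+\Bigl(\frac b2+\frac u{8b}\Bigr)I(r)+C\theta .
\end{equation}
\end{lemma}

\begin{proof}
Put $\kappa:=\theta/\ell$. We treat the modes in $R_0:=\{1-a\le\kappa^2\}$ and in $R:=\{\kappa^2<1-a<r^2\}$ separately.

Let $f$ be the orthogonal projection of $\sigma$ onto the modes in $R_0$, and let $\Pi$ be the orthogonal projection onto the functions that are constant on each block. The Laplacian of an $\ell\times\ell$ square has spectral gap at least $4/\ell^2$, so
\[
 \norm{f-\Pi f}^2\le\frac{\ell^2}4(f,\cL f)\le\ell^2\kappa^2\norm f^2=\theta^2\norm f^2 .
\]
Since $\norm f^2\le\norm\sigma^2\le S^2N$, it follows that
\[
 \norm f^2=(f,\Pi\sigma)+(f-\Pi f,\sigma)\le\tfrac12\norm f^2+\tfrac12\norm{\Pi\sigma}^2+\theta S^2N .
\]
Now $\norm{\Pi\sigma}^2=\ell^2\sum_BM_B^2$. Taking expectations gives
\begin{equation}\label{eq:low-modes}
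 \Av[G\,\ind_{R_0}]\le\frac1n\sum_B\rho(M_B^2)+2\theta S^2 .
\end{equation}

For the modes in $R$, apply Proposition~\ref{prop:infrared} with $\eta:=\theta\kappa^2$, with $W=\gamma=0$ outside $R$, and with
\[
 \gamma:=bs+\frac1{\beta\theta(1-a)},\qquad W:=\frac a{4(1-a)\gamma}\qquad\text{on }R .
\]
The left side of \eqref{eq:infrared} is then $\Av[aG\,\ind_R]$. Riemann sums over $R$ converge as $L\to\infty$, so for large $L$,
\[
 \Av[as\,\ind_R]\le I(r)+\theta,\qquad \Av\bigl[(1-a)^{-1}\ind_R\bigr]\le C\log(2/\kappa).
\]
Together with \eqref{eq:beta-condition}, this bounds the first term on the right of \eqref{eq:infrared}:
\[
 \Av\bigl[2(1-a)W\gamma^2\bigr]=\tfrac12\Av[a\gamma\,\ind_R]\le\frac b2I(r)+C\theta .
\]
For the second term, $\gamma\ge bs$ gives
\[
 \Av[W]\le\Av\bigl[(1+a)W\bigr]\le\frac{\Av[as\,\ind_R]}{4b}\le\frac{I(r)+\theta}{4b}.
\]
For the third term, we have on $R$
\[
 \frac W{2\beta}\le\frac\theta8,\qquad 2\eta(1-a)W^2\gamma^2=\frac{\eta a^2}{8(1-a)}\le\frac\theta8,
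\]
so this term is at most $\theta S^2/4$ by \eqref{eq:sum-rule}. Finally, $C\eta\Av[W]^2\le C\theta$ and $\cE(\rho)/(\eta N)\le\theta$. Hence
\[
 \Av[aG\,\ind_R]\le\Bigl(\frac b2+\frac u{8b}\Bigr)I(r)+C\theta,
\]
and adding \eqref{eq:low-modes} proves the lemma.
\end{proof}

The next proposition is our coarse-graining estimate. To treat the two theorems together, we set $\eps_*:=\eps$ in the setting of Theorem~\ref{thm:main} and $\eps_*:=1$ in the setting of Theorem~\ref{thm:transfer}.

\begin{proposition}\label{prop:coarse}
Assume the hypotheses of Theorem~\ref{thm:main} or of Theorem~\ref{thm:transfer}. There exist $m>0$ and $\theta\in(0,1/2]$ with the following property. If $\ell^2\ge1/\eps_*$, if \eqref{eq:beta-condition} holds, and if $L$ is a sufficiently large multiple of $2\ell$, then for every state $\rho$,
\begin{equation}\label{eq:coarse}
 \cE(\rho)\le\theta^4n\quad\Longrightarrow\quad\frac1n\sum_B\rho(M_B^2)\ge2m^2 .
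\end{equation}
In the setting of Theorem~\ref{thm:main}, $m$ and $\theta$ depend only on $S$.
\end{proposition}

\begin{proof}
Consider first the setting of Theorem~\ref{thm:main}, where $J_1+J_2\le t_0$. We have $\cE(\rho)/N\le\theta^4\eps$ and $\beta^{-1}\le\theta^2$. Lemma~\ref{lem:energies} thus gives $\max\{q_1,q_2\}\le q_3+\theta$ and $(1+J_1+J_2)q_3\ge S^2-C\theta$. For small $\theta$, it follows that
\[
 q_3\ge\frac{S^2}{1+t_0}-C\theta>0,\qquad u\le t_0(q_3+\theta).
\]
By \eqref{eq:sum-rule}, $q_3\le\Av[aG\,\ind_{\{a>0\}}]$. Lemma~\ref{lem:blocks} with $r=1$ and the choice of $b$ in \eqref{eq:margin} now yield
\[
 q_3\le\frac1n\sum_B\rho(M_B^2)+\frac{t_0I^2}8+\frac{q_3}2+C\theta .
\]
Therefore $n^{-1}\sum_B\rho(M_B^2)\ge\mu-C\theta$. We take $m^2:=\mu/4$ and choose $\theta$ so small that $C\theta\le\mu/2$.

In the setting of Theorem~\ref{thm:transfer}, suppose that the property fails for $m=\theta=1/j$, for every $j\ge2$. Then there are $\beta_j,\ell_j$ satisfying \eqref{eq:beta-condition}, and states $\rho_j$ violating \eqref{eq:coarse} on tori of side $L_j$. We may take $L_j\ge j$ so large that Lemma~\ref{lem:blocks} applies with each $r\in\{1,1/2,\dots,1/j\}$.

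Average $\rho_j$ over translations and pass to a subsequence along which all local expectations converge. The limit $\nu$ is a translation-invariant state on $\Z^2$. We have $\beta_j\to\infty$ and $\cE(\rho_j)/L_j^2\to0$. Moreover, restricting any periodic state to an $L\times L$ square shows that $\limsup_L E_0/N$ is at most its energy per site. By \eqref{eq:energy-upper}, $\nu$ is therefore a periodic ground state, once the sublattice rotation is undone.

Let $\widehat\nu$ be the spectral measure of $x\mapsto\nu(S^3_0S^3_x)$, and let $G_j$ be the function $G$ of $\rho_j$. The measures $L_j^{-2}\sum_kG_j(k)\delta_k$ converge weakly to $\widehat\nu$, since their Fourier coefficients converge. The function $a\ind_{\{1-a<r^2\}}$ is nonnegative, lower semicontinuous, and equal to $1$ at $k=0$. Thus \eqref{eq:blocks} gives, for every $r\in\{1,1/2,\dots\}$,
\[
 \widehat\nu(\{0\})\le\liminf_{j\to\infty}\Av\bigl[aG_j\ind_{\{1-a<r^2\}}\bigr]\le CI(r).
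\]
Hence $\widehat\nu(\{0\})=0$. But $\widehat\nu(\{0\})$ is the limit of the mean square order parameter along squares, so $\nu$ is not N\'eel ordered. This contradicts the hypothesis.
\end{proof}

\section{The chessboard estimate}\label{sec:chessboard}

We now pass from inequalities for states to probabilities under $\Pp$. The Golden--Thompson inequality bounds the right side of \eqref{eq:variational} above by $\log\omega(e^F)$, but we need the opposite direction. It holds up to a small error when $F$ varies slowly.

\subsection{Exponential moments}

For a real function $F$ of $\sigma$ and an edge $e=xy$, let $\delta_e(F)$ be the maximum of $\abs{F(\sigma)-F(\sigma')}$ over the pairs with $\sigma-\sigma'=\pm\ind_x\pm\ind_y$.

\begin{lemma}\label{lem:exponential}
If $\delta_e(F)\le1$ for every edge $e$, then
\[
 \log\omega(e^F)\le\sup_\rho\{\rho(F)-\beta\cE(\rho)\}+C\beta\sum_e\delta_e(F)^2 .
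\]
\end{lemma}

\begin{proof}
Let $w:=e^F/\omega(e^F)$. By Lemma~\ref{lem:reweight},
\[
 \beta\cE(\omega^w)\le\omega(w\log w)=\omega_w(F)-\log\omega(e^F),
\]
and $\cE(\omega_w)-\cE(\omega^w)=\omega_w(H)-\omega^w(H)$. Since $\omega$ commutes with $H$, we have $\omega^w(H)=\frac12\omega(wH+Hw)$. Therefore $\omega_w(H)-\omega^w(H)=\omega_w(\widetilde H)$, where
\[
 \widetilde H:=H-\tfrac12\bigl(w^{1/2}Hw^{-1/2}+w^{-1/2}Hw^{1/2}\bigr),\qquad
 \widetilde H_{\sigma\sigma'}=H_{\sigma\sigma'}\Bigl(1-\cosh\frac{F(\sigma)-F(\sigma')}2\Bigr).
\]
The diagonal of $\widetilde H$ vanishes. The contribution of an edge $e$ has at most four nonzero entries in each row and column, each bounded by $C\delta_e(F)^2$. Hence $\norm{\widetilde H}\le C\sum_e\delta_e(F)^2$, and
\[
 \log\omega(e^F)\le\omega_w(F)-\beta\cE(\omega_w)+C\beta\sum_e\delta_e(F)^2 .\qedhere
\]
\end{proof}

\subsection{Weak blocks and walls}

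Fix $m$ and $\theta$ as in Proposition~\ref{prop:coarse}. Until the end of Section~\ref{sec:peierls}, constants may also depend on $m$ and $\theta$. Let $\ell$ be the smallest power of $2$ such that
\begin{equation}\label{eq:ell}
 \ell\ge\max\{\beta^2,\eps_*^{-1/2}\}.
\end{equation}
For $\beta\ge1$ we have $\log\ell\le\log2+2\log\beta+\frac12\log(1/\eps_*)$. So \eqref{eq:beta-condition} holds whenever $\beta\ge C\log(2/\eps_*)$ with $C$ large enough.

\begin{definition}
A block $B$ is \emph{weak} if $\abs{M_B}<m$. An ordered pair $(B,B')$ of blocks sharing a side is a \emph{wall} if $M_B\ge m$ and $M_{B'}\le-m$.
\end{definition}

\begin{proposition}\label{prop:bad}
Let $c_1:=\min\{\theta^4/4,m^2\}$. There exists $C$ such that the following holds for $\beta\ge C\log(2/\eps_*)$ and all sufficiently large $L=2^j$. For every set $\cA$ of blocks, and every family $\cD$ of pairwise disjoint ordered pairs of adjacent blocks,
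\begin{align}
 \Pp[\text{every }B\in\cA\text{ is weak}]&\le e^{-c_1\beta\abs\cA},\label{eq:weak}\\
 \Pp[\text{every pair in }\cD\text{ is a wall}]&\le e^{-c_1\beta\abs\cD}.\label{eq:wall}
\end{align}
\end{proposition}

\begin{proof}
We first estimate the probability that all blocks are weak. Let
\[
 F:=-\frac{\beta\theta^4}{2m^2}\sum_BM_B^2 .
\]
For any state $\rho$, Proposition~\ref{prop:coarse} says that either $\beta\cE(\rho)>\beta\theta^4n$ or $\rho(F)\le-\beta\theta^4n$. Since $F\le0$ and $\cE\ge0$, in both cases $\rho(F)-\beta\cE(\rho)\le-\beta\theta^4n$. Also $\delta_e(F)\le C\beta/\ell^2$, which is at most $1$ for large $\beta$. By \eqref{eq:ell},
\[
 \beta\sum_e\delta_e(F)^2\le C\beta^3n/\ell^2\le Cn .
\]
If all blocks are weak, then $F\ge-\beta\theta^4n/2$. Markov's inequality and Lemma~\ref{lem:exponential} give, for large $\beta$,
\[
 \Pp[\text{all blocks are weak}]\le\exp\bigl[-\tfrac12\beta\theta^4n+Cn\bigr]\le e^{-c_1\beta n}.
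\]
Proposition~\ref{prop:RP}(ii) turns this into \eqref{eq:weak}.

For \eqref{eq:wall}, let $F:=2\beta m\sum_{(B,B')\in\cD}(M_B-M_{B'})$. Given a state $\rho$, put $g_x:=\rho(\sigma_x)$ and $d_{BB'}:=\rho(M_B-M_{B'})$. Join each site of $B$ to its translate in $B'$ by a straight path of length $\ell$. This writes $d_{BB'}$ as a sum of terms $c_{xy}(g_x-g_y)$ over edges inside $B\cup B'$, with $\abs{c_{xy}}\le1/\ell$ and $\sum\abs{c_{xy}}=\ell$. In particular $\sum c_{xy}^2\le1$. By the Cauchy--Schwarz inequality, the disjointness of the pairs, and \eqref{eq:GD},
\[
 \frac12\sum_{\cD}d_{BB'}^2\le\frac12(g,\cL g)\le\cE(\rho).
\]
Consequently,
\[
 \rho(F)-\beta\cE(\rho)\le\beta\sum_{\cD}\bigl(2md_{BB'}-\tfrac12d_{BB'}^2\bigr)\le2\beta m^2\abs\cD .
\]
At most $8\ell^2\abs\cD$ edges have $\delta_e(F)\ne0$, and $\delta_e(F)\le4\beta m/\ell^2$. So the error term in Lemma~\ref{lem:exponential} is at most $C\abs\cD$. If every pair is a wall, then $F\ge4\beta m^2\abs\cD$. Markov's inequality bounds the probability of this by $\exp[(-2\beta m^2+C)\abs\cD]$, which proves \eqref{eq:wall} for large $\beta$.
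\end{proof}

\section{Long-range order}\label{sec:order}

\subsection{The Peierls argument}\label{sec:peierls}

View the blocks as the vertices of a square grid of side $L/\ell$, discarding the edges that wrap around the torus. Call an edge $BB'$ of this grid \emph{open} if neither block is weak and $M_BM_{B'}>0$, and \emph{closed} otherwise.

\begin{lemma}\label{lem:peierls}
Under the assumptions of Proposition~\ref{prop:bad}, any two distinct blocks $B,B'$ satisfy
\[
 \Pp[B\text{ and }B'\text{ are not joined by an open path}]\le\sum_{j\ge1}\bigl(144\,e^{-c_1\beta/8}\bigr)^j=:p_\beta .
\]
\end{lemma}

\begin{proof}
An edge can be closed for four reasons: one of its two endpoints is weak, or one of its two orientations is a wall. Fix $j$ edges and a reason for each. If at least half of the reasons are of the first kind, then at least $j/8$ specified blocks are weak. Otherwise at least $j/2$ specified pairs are walls, and at least $j/8$ of these are pairwise disjoint, because the edges of the grid split into four matchings. By Proposition~\ref{prop:bad}, the $j$ edges are all closed with probability at most $(4e^{-c_1\beta/8})^j$.

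If $B$ and $B'$ are not joined, then some minimal edge cut separating them is entirely closed. We count the minimal cuts with $j$ edges. By planar duality, such a cut is dual to a self-avoiding path or cycle.

We claim that the cut contains an edge inside the $\ell^\infty$-ball of radius $j$ around $B$ or around $B'$. This is clear if one of the balls is the whole grid. Otherwise each ball contains a $(j+1)\times(j+1)$ square. Pairing the rows of one square with the columns of the other gives $j+1$ edge-disjoint paths between the two squares. If neither ball contained an edge of the cut, each of these paths would have to contain one, which is impossible.

The two balls contain at most $4(2j+1)^2$ edges, and each edge lies on at most $j3^{j-1}$ of the dual paths or cycles. So there are at most $4j(2j+1)^23^{j-1}\le36^j$ cuts, and a union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:transfer}]
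If $B\ne B'$ are joined by an open path, then $M_BM_{B'}\ge m^2$. In any case $M_BM_{B'}\ge-S^2$. Lemma~\ref{lem:peierls} gives
\[
 \omega(M_BM_{B'})\ge m^2-(m^2+S^2)p_\beta\ge m^2/2
\]
for $\beta\ge C\log(2/\eps_*)$, after increasing $C$. Since $M=n^{-1}\sum_BM_B$, we obtain $\omega(M^2)\ge(1-1/n)m^2/2$ for all large $L=2^j$. Undoing the sublattice rotation yields the inequality in \eqref{eq:LRO} with $c=m^2/2$. In the setting of Theorem~\ref{thm:main}, all constants depend only on $S$ and $\eps_*=\eps$. In the setting of Theorem~\ref{thm:transfer}, we take $\beta_0=C\log2$.
\end{proof}

\subsection{Symmetry breaking and optimality of the logarithm}\label{sec:optimal}

Let $\omega_h$ be the Gibbs state of $H_h:=H-hNM$; in the original variables, $h$ is a staggered field. Define $m_*\ge0$ by $m_*^2:=\limsup_{L\to\infty}\omega(M^2)$. Part (i) below is a version of a known inequality \cite{DLS78,KT93}, and part (ii) is the argument of \cite{MW66} with an anisotropy added.

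\begin{proposition}\label{prop:optimal}
Let $S\ge1/2$, $J_1,J_2\in[0,1]$ and $\beta>0$.
\begin{enumerate}
\item[(i)] For $0<h\le1/(2\beta)$, we have $\limsup_{L\to\infty}\omega_h(M)\ge m_*-C\beta^2h$.
\item[(ii)] If $\eps>0$, then $m_*^2\le C\beta/\log(2/\eps)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $m'<m_*$. The variable $M$ is bounded and symmetric under $\Pp$, so $\Pp[M\ge m']$ is bounded below by some $c'>0$ along a sequence of tori. Apply Lemma~\ref{lem:exponential} to $F=\beta hNM$, for which $\delta_e(F)\le2\beta h$. By \eqref{eq:variational} and the convexity of $h\mapsto\log\Tr e^{-\beta H_h}$,
\[
 \beta hNm'+\log c'\le\log\omega(e^F)\le\beta hN\omega_h(M)+C\beta^3h^2N .
\]
Dividing by $\beta hN$ and letting $L\to\infty$ and then $m'\uparrow m_*$ proves (i).

For (ii), we may assume $J_1=1-\eps$, by a global rotation about the third axis in \eqref{eq:H-AF}. Let $X_k:=\sum_xe^{ik\cdot x}S^2_x$ and $Y_k:=\sum_xe^{-ik\cdot x}S^1_x$, so that $[X_k,Y_k]=-iNM$. The edge term of $H$ equals $\eps S^1_xS^1_y$ plus an operator commuting with $S^2_x+S^2_y$. Hence
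\[
 \norm{[X_k^*,[H_h,X_k]]}\le CN(1-a(k)+\eps+h).
\]
Bogoliubov's inequality \cite{MW66} states that
\[
 \abs{\omega_h([X_k,Y_k])}^2\le\frac\beta2\,\omega_h(Y_kY_k^*+Y_k^*Y_k)\,\omega_h([X_k^*,[H_h,X_k]]).
\]
Since $\sum_k\omega_h(Y_k^*Y_k)=\sum_k\omega_h(Y_kY_k^*)\le N^2S^2$, summing over $k$ gives
\[
 \omega_h(M)^2\Av\bigl[(1-a+\eps+h)^{-1}\bigr]\le C\beta .
\]
As $L\to\infty$ and then $h\downarrow0$, the average converges to an integral that is at least $C^{-1}\log(2/\eps)$. Part (i) now implies (ii).
\end{proof}

Limits of $\omega_h$ as $L\to\infty$ and then $h\downarrow0$ are KMS states of the zero-field model \cite{BR97}. Whenever the inequality in \eqref{eq:LRO} holds, part (i) provides such a state with staggered magnetization at least $\sqrt c$ in the original variables. A global rotation by $\pi$ about the first axis gives a second one with the opposite staggered magnetization. Part (ii) shows that no bound of the form \eqref{eq:LRO}, with $c$ independent of $\eps$, can hold when $\beta=o(\log(1/\eps))$.

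\end{document}
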